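\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conditions}[theorem]{Conditions}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\thalf}{\tfrac12}
\newcommand{\one}[1]{\mathbf{1}\{#1\}}
\newcommand{\starsum}{\sideset{}{^*}\sum}

\title[Mean values of $\mathrm{GL}_4$ $L$-functions over Galois orbits]{Mean values of $\mathrm{GL}_4$ $L$-functions over Galois orbits,\\ with applications to Siegel modular forms}
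\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Radziwi\l\l\ and Yang showed that a cuspidal automorphic representation $\pi$ of $\GL_4$ over $\Q$ has infinitely many Dirichlet twists with nonzero central value. We prove that $100\%$ of the twists have nonzero central value whenever $\pi$ is unitary, cohomological and of symplectic type. This applies to the spinor $L$-functions of genus two Siegel eigenforms of general type.

The result comes from a mean value theorem valid for every unitary cuspidal $\pi$ on $\GL_4$: the average of $L(\frac12,\pi\otimes\chi)$ over the Galois orbit of $\chi$ is $1+o(1)$ for almost all $\chi$. We assume no form of the Ramanujan or Sato--Tate conjectures. The main new ingredient is a dispersion estimate, just past the range of the large sieve, for residue classes which are roots of unity.
\end{abstract}

\maketitle
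\tableofcontents

\section{Introduction}

\subsection{Nonvanishing of twists}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\Q$. One expects $L(\frac12,\pi\otimes\chi)$ to be nonzero for all primitive Dirichlet characters $\chi$ outside a set of density zero. As $n$ grows it quickly becomes hard to find even one such $\chi$.

Infinitely many were found by Shimura \cite{Shi} and Rohrlich \cite{Roh89} for $n=2$, and by Luo \cite{Luo} for $n=3$, following Barthel--Ramakrishnan \cite{BR}. The case $n=4$ is at the limit of the large sieve: there are about $Q^2$ characters of conductor at most $Q$, and the approximate functional equation has about $Q^2$ terms. Radziwi\l\l\ and Yang \cite{RY} settled this case by averaging over a specially constructed sparse set of conductors. They obtain $\gg Q^2/(\log Q)^4$ nonvanishing twists. Li--Li--Lin \cite{LLL} treat the product of a $\GL_3$ and a $\GL_1$ $L$-function. For symplectic cohomological $\pi$ which have a second critical point and satisfy local conditions at $p$, Dimitrov--Januszewski--Raghuram \cite{DJR} use $p$-adic methods to handle characters of $p$-power conductor. None of these degree four results reaches a positive proportion of all characters.

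We say that $\pi$ on $\GL_4$ is of \emph{symplectic type} if it has a Shalika model. Equivalently, a twist of its partial exterior square $L$-function has a pole at $s=1$. For cohomological $\pi$ of this type we prove the expected statement.

\begin{theorem}[Nonvanishing of almost all twists]\label{thm:nonvanishing}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_4$ over $\Q$ which is cohomological and of symplectic type. Then $L(\frac12,\pi\otimes\chi)\neq0$ for $100\%$ of primitive Dirichlet characters $\chi$, ordered by conductor. If $N$ is the conductor of $\pi$, then for every $\eps>0$,
\[
\#\big\{\chi \text{ primitive of conductor } q\leqslant Q \,:\, (q,N)=1,\ L(\thalf,\pi\otimes\chi)=0\big\}\ll_{\pi,\eps}\frac{Q^2}{(\log\log Q)^{1-\eps}}.
\]
\end{theorem}

\begin{corollary}[Siegel modular forms]\label{cor:siegel}
Let $F_1,\dots,F_k$ be cuspidal Siegel eigenforms of genus two, of weight at least $3$ and of general type, each either of full level or a paramodular newform. For $100\%$ of primitive $\chi$, the twisted spinor $L$-functions $L(s,F_i\otimes\chi)$ are all nonzero at the central point.
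\end{corollary}

In full level, ``general type'' just means that the form is not a Saito--Kurokawa lift.

\subsection{Mean values over Galois orbits}

Fix a number field $E$. The group $\Gal(\bar\Q/E)$ acts on the primitive characters modulo $q$ by $\chi^\sigma=\sigma\circ\chi$. Rohrlich \cite{Roh84} used this action to study modular forms in cyclotomic towers. When the central values are algebraic they vanish along whole orbits, so a nonzero orbit average makes every value in the orbit nonzero. Chinta \cite{Chi} carried this out on $\GL_2$ for prime conductors, and Khan--Mili\'cevi\'c--Ngo \cite{KMN} studied orbit averages on $\GL_1$ for prime power conductors.

On $\GL_4$ an orbit has fewer than $q$ elements while the $L$-functions have conductor about $q^4$, so an individual orbit is far too small for present methods. Our second theorem evaluates the average for almost all orbits.

\begin{theorem}[Mean values over Galois orbits]\label{thm:orbits}
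Let $\pi$ be any unitary cuspidal automorphic representation of $\GL_4$ over $\Q$, of conductor $N$. Let $E$ be a number field and $\eps>0$. For large $Q$ there is a set $\cQ$, consisting of all but $O(Q(\log\log Q)^{-1+\eps})$ of the integers in $(Q,2Q]$ coprime to $N$, such that
\[
\sum_{q\in\cQ}\ \sum_{\cO}\ \Big|\sum_{\chi\in\cO}\big(L(\thalf,\pi\otimes\chi)-1\big)\Big|\ll\frac{Q^2}{(\log\log Q)^4}.
\]
Here $\cO$ runs over the $\Gal(\bar\Q/E)$-orbits of primitive characters modulo $q$.
\end{theorem}

This also strengthens \cite{RY} for representations with no algebraic structure. Let $\sum^*$ denote a sum over primitive characters, and let $\phi^*(q)$ be their number modulo $q$.

\begin{corollary}[Almost all conductors]\label{cor:moduli}
Let $\pi$ be as in Theorem \ref{thm:orbits}. For all but $O(Q(\log\log Q)^{-1+\eps})$ of the $q\in(Q,2Q]$ with $(q,N)=1$ and $q\not\equiv2\bmod 4$,
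\[
\frac1{\phi^*(q)}\starsum_{\chi\bmod q}L(\thalf,\pi\otimes\chi)=1+O\Big(\frac1{\log\log Q}\Big).
\]
Moreover $L(\frac12,\pi\otimes\chi)\ne0$ for $\gg Q^2/(\log Q)^{1+\eps}$ primitive characters of conductor in $(Q,2Q]$.
\end{corollary}

\begin{remark}
To pass from Theorem \ref{thm:orbits} to Theorem \ref{thm:nonvanishing} we use only that, for some number field $E$,
\begin{equation}\label{eq:galois}
L(\thalf,\pi\otimes\chi)=0\iff L(\thalf,\pi\otimes\chi^\sigma)=0\qquad\text{for all primitive $\chi$ and all }\sigma\in\Gal(\bar\Q/E).
\end{equation}
So Theorem \ref{thm:nonvanishing} holds for any unitary cuspidal $\pi$ on $\GL_4$ satisfying \eqref{eq:galois}. Deligne's conjectures predict \eqref{eq:galois} when $\pi$ comes from an abelian surface, for instance. Without \eqref{eq:galois} we do not obtain a positive proportion. The method says nothing about prime conductors.
\end{remark}

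\subsection{Techniques and ingredients}

For a typical modulus $q$, the part of $(\Z/q)^\times$ whose order is free of small primes is cyclic. A typical Galois orbit is therefore nearly a union of cosets of a large group of characters. Averaging $\chi(n)$ over such a coset confines $n$ to a few roots of unity modulo $q$. We split the approximate functional equation into ranges and use a different group of characters for each range.

Following Luo \cite{Luo} and Radziwi\l\l--Yang \cite{RY}, we make the first sum a little longer than $Q^2$ and the dual sum a little shorter. The saving in the dual sum then comes from a small factor of $q$ and Deligne's bounds. This idea is theirs; see also \cite{BM}. We recast it as a large sieve inequality, Lemma \ref{lem:kllarge}, which tolerates arbitrary behaviour on the rest of the modulus.

The terms $n\approx Q^2$ of the first sum are the main difficulty. As in \cite{RY}, we pull a small factor out of $n$ and use the dispersion method in the manner of Green \cite{Gre}, Granville--Shao \cite{GS} and Fouvry--Radziwi\l\l\ \cite{FR}. Those arguments treat a fixed residue class, and rest on the Duke--Friedlander--Iwaniec bound for Kloosterman fractions \cite{DFI}. Our residue classes are roots of unity which vary with $q$, and that bound does not apply to them.

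We get around this in Proposition \ref{prop:dispersion}. Almost every $q$ has several large prime factors $v$ for which $(v-1)/2$ has no small prime factor. Modulo such a prime our roots of unity are $\pm1$. We let three of these primes vary and freeze the rest of the two moduli in the dispersion sum. Reciprocity and Cauchy--Schwarz then leave a very short bilinear Kloosterman sum whose numerator and modulus we do not control. Karatsuba's method \cite{Kar}, in the form given by Bourgain--Garaev \cite{BG}, is uniform in both. Its saving is very small, but it is enough. The same uniformity was exploited by Friedlander--Iwaniec \cite{FI} for the Brun--Titchmarsh theorem.

\subsection{Outline and setup}

Section \ref{sec:strategy} splits the central value into three terms and replaces orbits by cosets. Section \ref{sec:groundwork} collects general lemmas. Section \ref{sec:kernel} analyzes sums of characters over cosets and contains the dispersion estimate. Section \ref{sec:proofs} bounds the three terms and proves the theorems. Two routine proofs are deferred to Appendix \ref{sec:aux}, and Appendix \ref{sec:glossary} lists notation.

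Throughout, $\pi$ is a unitary cuspidal automorphic representation of $\GL_4$ over $\Q$ of conductor $N$, with
\[
L(s,\pi)=\sum_{n\geqslant1}\frac{\lambda(n)}{n^s}=\prod_p\prod_{i=1}^4\big(1-\alpha_i(p)p^{-s}\big)^{-1}.
\]
We fix $E$ and $0<\eps<\frac14$, and take $Q$ large. Implied constants may depend on $\pi$, $E$ and $\eps$. Put
\begin{gather*}
\cL=\log\log Q,\qquad P_a=\exp\big((\log Q)^a\big),\qquad w=P_{0.95},\qquad B=\exp(\cL^3),\qquad Y_j=2^j\cL^{1-\eps},\\
X=Q^2e^{2Y_0},\qquad X_1=Q^2\exp(-\cL^4),\qquad z_1=e^{4Y_0},\qquad z_2=(\log Q)^2.
\end{gather*}
The quantity $e^{Y_0}$ is $(\log Q)^{o(1)}$ but exceeds every power of $\cL$. For $0<a<b$, every fixed power of $\exp(\cL^4)$ is smaller than $P_a$, and every fixed power of $P_a$ is smaller than $P_b$.

We write $e(x)=e^{2\pi ix}$, and $\|a\|$ for the $\ell^2$ norm of a sequence. An integer is \emph{$z$-smooth} if its prime factors are all at most $z$, and \emph{$z$-rough} if they all exceed $z$. If $\theta\in\Q/\Z$ and $n$ is coprime to the order of $\theta$, then $\bar n\theta$ is formed with the inverse of $n$ modulo that order.

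\section{Strategy}\label{sec:strategy}

\subsection{The approximate functional equation}

Let $\chi$ be primitive modulo $q>1$ with $(q,N)=1$ and $\chi(-1)=\pm1$. Let $g(\chi)=\tau(\chi)/\sqrt q$ be its normalized Gauss sum. The function $L(s,\pi\otimes\chi)=\sum\lambda(n)\chi(n)n^{-s}$ is entire, grows polynomially in vertical strips, and satisfies
\[
L(s,\pi\otimes\chi)=\epsilon(\chi)\,(Nq^4)^{\frac12-s}\,G_\pm(s)\,L(1-s,\tilde\pi\otimes\bar\chi),\qquad \epsilon(\chi)=\omega_\pm(q)\,\chi(N)\,g(\chi)^4.
\]
Here $\omega_\pm(q)$ has modulus $1$ and depends only on $\pi$, $q$ and the sign. The ratio of gamma factors $G_\pm$ is holomorphic for $\Re s\leqslant\frac12$, and grows polynomially in vertical strips there. See \cite{BR,LRS,Luo}.

Fix a smooth nonincreasing function $\Psi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Its Mellin transform $\tilde\Psi$ decays rapidly in vertical strips, and its only pole is at $0$, with residue $1$. We move $\int_{(2)}L(\frac12+s,\pi\otimes\chi)\tilde\Psi(s)X^s\,ds$ to the line $\Re s=-2$ and apply the functional equation. This gives
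\begin{equation}\label{eq:afe}
L(\thalf,\pi\otimes\chi)-1=A_{\rm short}(\chi)+A_{\rm long}(\chi)+A_{\rm dual}(\chi),
\end{equation}
where
\begin{align*}
A_{\rm short}(\chi)&=\sum_{n>1}\frac{\lambda(n)\chi(n)}{\sqrt n}\Psi\Big(\frac n{X_1}\Big),\\
A_{\rm long}(\chi)&=\sum_{n}\frac{\lambda(n)\chi(n)}{\sqrt n}\Big(\Psi\Big(\frac nX\Big)-\Psi\Big(\frac n{X_1}\Big)\Big),\\
A_{\rm dual}(\chi)&=\epsilon(\chi)\sum_n\frac{\overline{\lambda(n)\chi(n)}}{\sqrt n}\Psi^*_\pm\Big(\frac{nX}{Nq^4}\Big),
\end{align*}
and, for any $c>0$,
\begin{equation}\label{eq:dualweight}
\Psi_\pm^*(y)=-\frac1{2\pi i}\int_{(c)}G_\pm(\thalf-s)\tilde\Psi(-s)y^{-s}\,ds.
\end{equation}

\subsection{The set of conductors}

For a prime $p$ and $z\geqslant2$, let $h_z(p)$ be the largest $z$-smooth divisor of $p-1$. We take $\cQ$ to be the set of $q\in(Q,2Q]$ coprime to $N$ which satisfy the following.

\begin{conditions}\label{cond}\leavevmode
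\begin{enumerate}[label=(\roman*)]
\item The largest squarefull divisor of $q$ is at most $B$, and $\prod_{p\mid q}h_{z_2}(p)\leqslant B$.
\item For $i=1,2,3,4$ there is a prime $v\parallel q$ in $(P_{0.94+i/100},P_{0.95+i/100}]$ with $h_{z_1}(v)=2$. We call the least one $v_i(q)$.
\item If $v,v'>w$ are distinct primes dividing $q$, then $|k\log v-k'\log v'|>(\log Q)^{0.8}$ for all integers $1\leqslant k,k'\leqslant(\log Q)^{0.06}$.
\item For each $j\geqslant0$ with $Y_j\leqslant2\log Q$ there is a prime $p\parallel q$ in $(\exp(Y_j^\eps),\exp(Y_j/2)]$ with $h_{Y_j^{20}}(p)\leqslant p^{1/8}$. We call the least one $p_j(q)$.
\end{enumerate}
\end{conditions}

\begin{lemma}\label{lem:good}
All but $O(Q\cL^{-1+2\eps})$ integers $q\leqslant2Q$ satisfy Conditions \ref{cond}.
\end{lemma}

The proof is in Appendix \ref{sec:aux}. Both it and the next lemma use a standard consequence of the Brun--Titchmarsh inequality: uniformly in $d\geqslant1$,
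\begin{equation}\label{eq:BT}
\sum_{\substack{p\leqslant2Q\\p\equiv1\bmod d}}\frac1p\ll\frac{\cL}{\phi(d)}.
\end{equation}

\subsection{From orbits to cosets}

Let $H_z(p)$ be the group of characters modulo $p$ of $z$-rough order, and write $h=h_z(p)$. This group has index $h$, and it consists of the characters which are trivial on the $h$-th roots of unity. Its members have odd order, so they are even. For a coset $C=\eta_CH_z(p)$, orthogonality gives
\begin{equation}\label{eq:coset}
\sum_{\eta\in C,\ \eta\neq1}\eta(y)=\frac{p-1}h\,\eta_C(y)\,\one{y^h\equiv1\bmod p}-\one{C=H_z(p)}\,\one{p\nmid y}.
\end{equation}

A \emph{$z$-system} $H$ is a choice, for each $q\in\cQ$, of a set $S(q)$ of primes $p\parallel q$. It determines a subgroup $H(q)=\prod_{p\in S(q)}H_z(p)$ of the characters modulo $q$. Let $F$ be a function on primitive characters with conductor in $\cQ$, and set $F=0$ on imprimitive characters. Define
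\[
\|F\|_2^2=\frac1{Q^2}\sum_{q\in\cQ}\sum_{\chi\bmod q}|F(\chi)|^2,\qquad
\|F\|_{\Gal}=\frac1{Q^2}\sum_{q\in\cQ}\sum_{\cO}\Big|\sum_{\chi\in\cO}F(\chi)\Big|,\qquad
\|F\|_H=\frac1{Q^2}\sum_{q\in\cQ}\sum_{C}\Big|\sum_{\chi\in C}F(\chi)\Big|,
\]
where $\cO$ runs over Galois orbits and $C$ over cosets of $H(q)$. The last two are seminorms, and both are $\ll\|F\|_2$. To prove Theorem \ref{thm:orbits} we must bound $\|\cdot\|_{\Gal}$ for each term of \eqref{eq:afe}.

\begin{lemma}[Orbits and cosets]\label{lem:cosets}
If $z$ is large in terms of $E$, then for every $z$-system $H$,
\[
\|F\|_{\Gal}\leqslant\|F\|_H+O\big(\cL z^{-1/2}\|F\|_2\big).
\]
\end{lemma}

\begin{proof}
Let $\cR$ be the set of characters $\chi\bmod q$, with $q\in\cQ$, such that every prime $\varpi>z$ dividing $\phi(q)$ divides it exactly once and also divides the order of $\chi$. By \eqref{eq:BT}, there are $O(Q\cL/\varpi)$ integers $q\leqslant2Q$ with $\varpi\mid\phi(q)$, and $O(Q\cL^2/\varpi^2)$ with $\varpi^2\mid\phi(q)$. If $\varpi\parallel\phi(q)$, a proportion $1/\varpi$ of the characters have order coprime to $\varpi$. Summing over $\varpi>z$, we find that $O(Q^2\cL^2/z)$ characters lie outside $\cR$.

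Suppose a coset $C$ of $H(q)$ meets $\cR$. Then $t=\#H(q)$ is squarefree and coprime to $\phi(q)/t$. So $C=\chi'H(q)$ for some $\chi'$ of order dividing $\phi(q)/t$, and $C\cap\cR$ is the set of $\chi'\eta$ with $\eta$ a generator of $H(q)$. Choose $M_E$ such that $E\cap\Q^{\rm ab}\subseteq\Q(\zeta_{M_E})$. For $z\geqslant M_E$ we have $(t,M_E)=1$. Hence, for any $b$ coprime to $t$, some $\sigma\in\Gal(\bar\Q/E)$ fixes the roots of unity of order dividing $\phi(q)/t$ and sends $\zeta_t$ to $\zeta_t^b$. Thus $C\cap\cR$ lies in a single orbit.

It follows that $\|F\mathbf 1_\cR\|_{\Gal}\leqslant\|F\mathbf 1_\cR\|_H$. Removing $\mathbf 1_\cR$ changes each side by at most $Q^{-2}\sum_{\chi\notin\cR}|F(\chi)|$, and Cauchy--Schwarz finishes the proof.
\end{proof}

An \emph{$H$-kernel} is a function on $\Z$ of the form
\begin{equation}\label{eq:kernel}
K(n)=\sum_{q\in\cQ}K_q(n),\qquad K_q(n)=\starsum_{\chi\bmod q}\xi(\chi)\chi(n),
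\end{equation}
where $|\xi|\leqslant1$ and $\xi$ is constant on cosets of $H(q)$. If $F(\chi)=\sum_na_n\chi(n)$, then choosing $\xi$ to remove the absolute values gives
\begin{equation}\label{eq:duality}
\|F\|_H=Q^{-2}\sum_na_nK(n)\qquad\text{for some $H$-kernel $K$.}
\end{equation}

\section{Groundwork}\label{sec:groundwork}

\subsection{Dirichlet coefficients}

Define $f$ and $\Lambda_f$ by
\[
\sum_n\frac{f(n)}{n^s}=\prod_p\prod_{i,j}\Big(1-\alpha_i(p)\overline{\alpha_j(p)}p^{-s}\Big)^{-1},\qquad \Lambda_f(p^k)=\Big|\sum_i\alpha_i(p)^k\Big|^2\log p,
\]
with $\Lambda_f=0$ off the prime powers. Then $f\log=f*\Lambda_f$. Cauchy's identity writes $f(p^k)$ as a sum of squared absolute values of Schur polynomials, one of which is $\lambda(p^k)$. So $|\lambda(n)|^2\leqslant f(n)$ for all $n$.

We have $|\alpha_i(p)|\leqslant p^{1/2-1/17}$ for every $p$ \cite{LRS,MS}. Hence the series above agrees with $L(s,\pi\times\tilde\pi)$ up to finitely many Euler factors which are holomorphic and nonzero on $\Re s\geqslant1$. That $L$-function has a simple pole at $s=1$, and no other poles or zeros in $\Re s\geqslant1$ \cite{JS,Sha}. The Wiener--Ikehara theorem now gives the first two of the estimates
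\begin{equation}\label{eq:RS}
\sum_{n\leqslant x}f(n)\asymp x,\qquad\sum_{n\leqslant x}\Lambda_f(n)\ll x,\qquad\Lambda_f(p^k)\leqslant16\,p^{15k/17}\log p .
\end{equation}

Call $n$ \emph{factorable} if its largest $P_{0.2}$-smooth divisor lies in $(P_{0.1},P_{0.3}]$.

\begin{lemma}\label{lem:factorable}
For $Q\leqslant x\leqslant Q^3$, the sum of $|\lambda(n)|^2$ over the $n\leqslant x$ which are not factorable is $\ll x(\log Q)^{-1/10}$.
\end{lemma}

The proof uses only \eqref{eq:RS}, and is in Appendix \ref{sec:aux}.

\subsection{Large sieve inequalities}

For $R,T\geqslant1$ and any class $x\bmod d$, the large sieve \cite[\S\S7.4--7.5]{IK} gives
\begin{equation}\label{eq:LS}
\sum_{\substack{r\leqslant R\\(r,d)=1}}\ \starsum_{\psi\bmod r}\Big|\sum_{\substack{n\leqslant T\\n\equiv x\bmod d}}a_n\psi(n)\Big|^2\ll\Big(\frac Td+R^2\Big)\sum_{\substack{n\leqslant T\\n\equiv x\bmod d}}|a_n|^2.
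\end{equation}

We smooth our sums with $\Phi(x)=(\sin\pi x/\pi x)^2$. This function is nonnegative, and it is $\gg1$ on $[-\frac12,\frac12]$. For $M\geqslant2$ and $|\beta|\leqslant\frac12$, Poisson summation gives
\begin{equation}\label{eq:fejer}
\sum_{n\in\Z}\Phi(n/M)e(n\beta)=M\,(1-M|\beta|)_+ .
\end{equation}

For a prime $p$ put
\[
\cK_p(y)=\frac{\sqrt p}{p-1}\sum_{\substack{\eta\bmod p\\\eta\neq1}}g(\eta)^4\,\bar\eta(y).
\]
This vanishes when $p\mid y$. Otherwise it is the normalized hyper-Kloosterman sum $\mathrm{Kl}_4(y;p)$, up to an error $O(p^{-5/2})$. The work of Deligne and Katz gives
\begin{equation}\label{eq:deligne}
\cK_p(y)\ll1,\qquad\sum_{y\bmod p}\cK_p(cy)\overline{\cK_p(c'y)}\,e\Big(\frac{jy}p\Big)\ll\sqrt p\quad\text{if }p\nmid cc'j;
\end{equation}
see \cite{FKM} or \cite[\S3]{RY}.

\begin{lemma}\label{lem:kllarge}
Let $R,T\geqslant1$, and let $c_r$ be arbitrary integers coprime to $p$. Then
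\[
\sum_{\substack{r\leqslant R\\p\nmid r}}\ \starsum_{\psi\bmod r}\Big|\sum_{n\leqslant T}a_n\psi(n)\cK_p(c_rn)\Big|^2\ll\sqrt p\,(T+R^2)\|a\|^2.
\]
\end{lemma}

\begin{proof}
By Gauss sums and orthogonality modulo each $r$, we may replace the $\psi(n)$ by the $e(n\theta)$, where $\theta\in\Q/\Z$ has order $r$. By duality and Schur's test it then suffices to bound, for each fixed $\theta$,
\[
\sum_{\theta'}\Big|\sum_{n\in\Z}\Phi\Big(\frac n{2T}\Big)\cK_p(c_rn)\overline{\cK_p(c_{r'}n)}\,e\big(n(\theta-\theta')\big)\Big|.
\]
Expand $\cK_p(c_rn)\overline{\cK_p(c_{r'}n)}$ in the characters $e(jn/p)$. By \eqref{eq:deligne}, the coefficient is $O(1)$ for $j=0$ and $O(p^{-1/2})$ otherwise. By \eqref{eq:fejer}, the remaining sum over $n$ is $O(T)$, and it vanishes unless $\theta'$ is within $1/2T$ of $\theta+j/p$. The $\theta'$ are $R^{-2}$-spaced, so each $j$ allows $O(1+R^2/T)$ of them. Summing over $j$ proves the lemma.
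\end{proof}

\subsection{Short Kloosterman sums}

\begin{theorem}[{Bourgain--Garaev \cite[Theorem 3]{BG}}]\label{thm:BG}
Let $(a,m)=1$, let $k,k'$ be positive integers, and let $|\beta_v|,|\beta'_{v'}|\leqslant1$. With $v,v'$ coprime to $m$,
\[
\Big|\sum_{v\leqslant V}\sum_{v'\leqslant V'}\beta_v\beta'_{v'}e\Big(\frac{a\,\overline{vv'}}m\Big)\Big|\leqslant\Omega\,VV'\left[\Big(\frac{V^{k-1}}{\sqrt m}+\frac{\sqrt m}{V^k}\Big)\Big(\frac{V'^{\,k'-1}}{\sqrt m}+\frac{\sqrt m}{V'^{\,k'}}\Big)\right]^{\frac1{2kk'}},
\]
where $\Omega=(2k)^{45k^2/k'}(2k')^{45k'^2/k}(\log m)^{2(k/k'+k'/k)}$.
\end{theorem}

The bound is trivial when $\sqrt m$ is close to a power of $V$ and also to a power of $V'$. Condition \ref{cond}(iii) is there to rule this out for every $m$ at once.

\begin{lemma}\label{lem:trilinear}
Let $U,V,V'\in[w/2,Q]$ be integers such that
\begin{equation}\label{eq:separated}
|k\log V-k'\log V'|\geqslant\thalf(\log Q)^{0.8}\qquad\text{for all integers }1\leqslant k,k'\leqslant(\log Q)^{0.06}.
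\end{equation}
Let $1\leqslant D\leqslant Q^3$ be an integer, and let $\cU$ be a set of primes in $(U,2U]$ not dividing $D$. For $u\in\cU$ let $|\alpha_u|\leqslant1$, and let $\vartheta_u\in\Q/\Z$ satisfy $uD\vartheta_u=0$ and $D\vartheta_u\neq0$. Then
\[
\sum_{v\leqslant V}\sum_{v'\leqslant V'}\Big|\sum_{u\in\cU}\alpha_u\,e\big(\overline{vv'}\,\vartheta_u\big)\Big|\ll\frac{UVV'}{P_{0.6}},
\]
where $v$ and $v'$ run over integers coprime to $D$ and to every $u\in\cU$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, the square of the left side is at most
\[
VV'\sum_{u,u'\in\cU}\Big|\sum_{v,v'}e\big(\overline{vv'}(\vartheta_u-\vartheta_{u'})\big)\Big|.
\]
The terms $u=u'$ contribute at most $U(VV')^2$, which is acceptable.

If $u\neq u'$, write $\vartheta_u-\vartheta_{u'}=a/m$ in lowest terms. Then $uu'\mid m\mid uu'D$, so $w^2/4\leqslant m\leqslant4Q^5$. Choose $k,k'$ with $V^{k-1}<\sqrt m\leqslant V^k$ and $V'^{\,k'-1}<\sqrt m\leqslant V'^{\,k'}$. Then $k,k'\ll(\log Q)^{0.05}$, so $\log\Omega\ll\cL(\log Q)^{0.1}$ in Theorem \ref{thm:BG}.

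Let $\delta$ and $\delta'$ be the distances from $\log\sqrt m$ to the nearest multiples of $\log V$ and $\log V'$. The product in square brackets in Theorem \ref{thm:BG} is at most $4e^{-\delta-\delta'}$. Suppose that $\delta+\delta'<\frac12(\log Q)^{0.8}$. Since $\log m\gg(\log Q)^{0.95}$, both nearest multiples would be positive, contradicting \eqref{eq:separated}. Hence the sum over $v,v'$ is $\ll VV'\exp(-c(\log Q)^{0.7})$ for some $c>0$, and the lemma follows.
\end{proof}

\section{Analyzing sums of characters over cosets}\label{sec:kernel}

One expects an $H$-kernel $K(n)$ to have size about $Q$, and $K(\ell n)$ to be uncorrelated with $K(\ell'n)$ when $\ell\ne\ell'$. This section proves versions of both statements for sums shorter than $Q^2$, where the large sieve is no longer sharp.

\subsection{Bounds}

\begin{lemma}[Mean square]\label{lem:meansquare}
Let $2\leqslant z\leqslant z_2$, let $H$ be a $z$-system with $v_1(q)\in S(q)$ for all $q\in\cQ$, and let $K$ be an $H$-kernel. For any integer $\ell\ne0$ and any $T\geqslant1$,
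\[
\sum_{\substack{1\leqslant n\leqslant T\\|\ell n|>1}}|K(\ell n)|^2\ll B^4Q^2\Big(T+\frac{Q^2}w\Big)\log(2|\ell|T).
\]
\end{lemma}

\begin{proof}
Let $(a_n)$ be supported on the range of summation, with $\|a\|=1$. Write $q=pr$ with $p=v_1(q)$. Then $w<p\leqslant 2Q$, and $h=h_z(p)\leqslant B$ by Condition \ref{cond}(i). Below, $p$ runs over the primes with these two properties. Summing \eqref{eq:coset} over the $h$ cosets of $H_z(p)$ gives
\[
\Big|\sum_na_nK(\ell n)\Big|\leqslant\sum_p\sum_{\substack{r\leqslant2Q/p\\p\nmid r}}\ \starsum_{\psi\bmod r}\bigg(p\sum_{\substack{x\bmod p\\x^h\equiv1}}\Big|\sum_{\ell n\equiv x\bmod p}a_n\psi(n)\Big|+\Big|\sum_{p\nmid\ell n}a_n\psi(n)\Big|\bigg).
\]
There are $O(Q^2/p^2)$ pairs $(r,\psi)$. By Cauchy--Schwarz and \eqref{eq:LS}, the right side is
\begin{equation}\label{eq:twoterms}
\ll Q\sum_p\sum_{x^h\equiv1}\Big(\frac Tp+\frac{Q^2}{p^2}\Big)^{1/2}\Big(\sum_{\ell n\equiv x\bmod p}|a_n|^2\Big)^{1/2}+\sum_p\frac Qp\Big(\sqrt T+\frac Qp\Big).
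\end{equation}
The second sum is $\ll Q(\cL\sqrt T+Q/w)$.

In the first sum, a given $n$ occurs for the prime $p$ only if $p$ divides the nonzero integer $\prod_{1\leqslant k\leqslant B}((\ell n)^k-1)$. So it occurs for $O(B^2\log(2|\ell|T))$ pairs $(p,x)$. By Cauchy--Schwarz, the first term of \eqref{eq:twoterms} is
\[
\ll Q\,\Big(B\Big(\cL T+\frac{Q^2}w\Big)\Big)^{1/2}\big(B^2\log(2|\ell|T)\big)^{1/2}.
\]
Taking the supremum over $(a_n)$ proves the lemma.
\end{proof}

\subsection{Fourier expansion}

For the rest of this section, $H$ is the $z_1$-system in which $S(q)$ consists of \emph{all} primes $p\parallel q$, and $K$ is an $H$-kernel. For $r\geqslant1$, let $\cX(r)$ be the set of $x\bmod r$ such that, for each prime $p\parallel r$,
\[
x\equiv0\bmod p\qquad\text{or}\qquad x^{h_{z_1}(p)}\equiv1\bmod p.
\]
Since $h+1\leqslant h^2$ for $h\geqslant 2$, Condition \ref{cond}(i) gives $\#\cX(q)\leqslant2B^3$ for $q\in\cQ$. By Condition \ref{cond}(ii), every $x\in\cX(q)$ is congruent to $0$, $1$ or $-1$ modulo each $v_i(q)$.

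\begin{lemma}\label{lem:fourier}
For $q\in\cQ$ there are numbers $c_q(x)$ such that, whenever $(\ell,q)=1$,
\[
K_q(\ell n)=\sum_{\substack{\theta\in\Q/\Z\\\text{of order }q}}\gamma_\ell(\theta)\,e(n\theta),\qquad\gamma_\ell(\theta)=\sum_{x\in\cX(q)}c_q(x)\,e(-x\bar\ell\theta).
\]
They satisfy $|c_q(x)|\leqslant B^2$, and $|c_q(x)|\leqslant B^2/w$ if some $v_i(q)$ divides $x$.
\end{lemma}

\begin{proof}
Only frequencies of order exactly $q$ occur, because the characters in \eqref{eq:kernel} are primitive. Their coefficients are $\gamma_\ell(\theta)=q^{-1}\sum_{x\bmod q}K_q(x)e(-x\bar\ell\theta)$.

By Condition \ref{cond}(i), $H(q)$ has at most $B^2$ cosets. The sum of $\chi(x)$ over the primitive characters in one coset is a product over the prime powers $p^k\parallel q$. For $k\geqslant2$ the factor has modulus at most $1$. For $k=1$ it is given by \eqref{eq:coset}. Adding the constant $\one{C=H_{z_1}(p)}$ to that factor does not change any Fourier coefficient of order $q$, and it turns the factor into
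\[
\frac{p-1}h\,\eta_C(x)\,\one{x^h\equiv1\bmod p}+\one{C=H_{z_1}(p)}\,\one{p\mid x}.
\]
The modified product is supported on $\cX(q)$. Its modulus is at most $q$, and at most $q/p$ if $p\parallel q$ divides $x$. Summing over the cosets proves the lemma.
\end{proof}

\subsection{The dispersion estimate}

\begin{proposition}[Correlations]\label{prop:dispersion}
Let $\ell\neq\ell'$ be positive integers not exceeding $P_{0.4}$, and let $M\geqslant Q^2/P_{0.4}$. Then
\[
\sum_{n\in\Z}\Phi(n/M)\,K(\ell n)\overline{K(\ell'n)}\ll\frac{MQ^2}{P_{0.5}}.
\]
\end{proposition}

\begin{proof}
Only the $q,q'\in\cQ$ with $(q,\ell)=(q',\ell')=1$ contribute, and we assume this throughout. By Lemma \ref{lem:fourier} and \eqref{eq:fejer}, the sum equals
\begin{equation}\label{eq:poisson}
M\sum_{q,q'}\ \sum_{|\nu|\leqslant4P_{0.4}}\Big(1-\frac{M|\nu|}{qq'}\Big)_{\!+}\ \sum_{\theta-\theta'=\nu/qq'}\gamma_\ell(\theta)\overline{\gamma_{\ell'}(\theta')},
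\end{equation}
where $\theta,\theta'\in\Q/\Z$ have orders $q,q'$.

\smallskip
\emph{Step 1: the terms $\nu=0$.} Here $q=q'$. By Parseval and orthogonality, the inner sum in \eqref{eq:poisson} is
\[
\frac1q\sum_{n\bmod q}K_q(\ell n)\overline{K_q(\ell'n)}=\frac{\phi(q)}q\starsum_{\chi\bmod q}|\xi(\chi)|^2\chi(\ell)\bar\chi(\ell').
\]
We have $\ell\not\equiv\pm\ell'\bmod v_1(q)$. Summing over cosets of $H_{z_1}(v_1(q))$ with \eqref{eq:coset} therefore bounds this by $q/v_1(q)$. The total contribution is $O(MQ^2/w)$.

\smallskip
\emph{Step 2: choosing three primes.} From now on $\nu\ne0$. The equation $\theta-\theta'=\nu/qq'$ forces $(q,q')\mid\nu$, and it has at most $(q,q')\leqslant|\nu|$ solutions. As $|\nu|<w$, the moduli $q$ and $q'$ share no prime factor above $w$.

Open $\gamma_\ell(\theta)$ and $\gamma_{\ell'}(\theta')$ as sums over $x\in\cX(q)$ and $x'\in\cX(q')$. By Lemma \ref{lem:fourier}, the terms in which some $v_i(q)$ divides $x$, or some $v_i(q')$ divides $x'$, contribute $O(MQ^2P_{0.4}^2B^{10}/w)$. We discard them.

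In each remaining term put $u=v_1(q)$, so that $x\equiv\kappa\bmod u$ with $\kappa=\pm1$. Also $x'$ is $\pm1$ modulo each of $v_2(q')$, $v_3(q')$ and $v_4(q')$, so two of these three signs agree. Let $(i,i')$ be the first pair of indices for which they do, and put $v=v_i(q')$ and $v'=v_{i'}(q')$. Then $x'\equiv\kappa'\bmod vv'$ with $\kappa'=\pm1$. Write
\[
q=ur,\qquad q'=vv'r',\qquad D=\ell'rr'.
\]
The primes $u,v,v'$ lie in disjoint ranges, and none of them divides $\nu\ell D$.

\smallskip
\emph{Step 3: the phase.} Put $\beta=uvv'\theta$ and $\beta'=uvv'\theta'$. These have orders $r$ and $r'$, and they satisfy $\beta-\beta'=\nu/rr'$. There are at most $|\nu|$ pairs $(\beta,\beta')$ with these properties, and the set of such pairs does not depend on $u,v,v'$. By the Chinese remainder theorem, each pair comes from exactly one solution $(\theta,\theta')$, namely
\[
\theta=\overline{uvv'}\,\beta+\frac{\nu\,\overline{vv'rr'}}u,\qquad\theta'=\overline{uvv'}\,\beta'-\frac{\nu\,\overline{urr'}}{vv'}.
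\]
Set $\rho=-x\bar\ell\beta+x'\overline{\ell'}\beta'$. Its order divides $rr'$, and it involves $x$ and $x'$ only through $x\bmod r$ and $x'\bmod r'$. The phase of our term is
\[
-x\bar\ell\theta+x'\overline{\ell'}\theta'=\overline{uvv'}\,\rho-\frac{\kappa\nu\,\overline{\ell vv'rr'}}u-\frac{\kappa'\nu\,\overline{uD}}{vv'}.
\]
Because $x'$ is the same small integer $\kappa'$ modulo $v$ and modulo $v'$, we can remove $vv'$ from the denominator by reciprocity:
\[
-\frac{\overline{uD}}{vv'}\equiv\frac{\overline{vv'}}{uD}-\frac1{\ell'qq'}\pmod 1.
\]
On the support of the weight in \eqref{eq:poisson} we have $|\nu|/qq'\leqslant1/M$. Hence
\[
e\big({-x\bar\ell\theta}+x'\overline{\ell'}\theta'\big)=e\big(\overline{vv'}\,\vartheta_u\big)+O\Big(\frac1M\Big),\qquad\vartheta_u=\bar u\rho-\frac{\kappa\nu\,\overline{\ell rr'}}u+\frac{\kappa'\nu}{uD}.
\]
The error term contributes $O(Q^2P_{0.4}^2B^{10})$ to \eqref{eq:poisson}. Finally,
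\[
D\vartheta_u=\frac{\nu(\kappa'-\kappa\ell'\bar\ell)}u\quad\text{in }\Q/\Z.
\]
So $uD\vartheta_u=0$, while $D\vartheta_u\neq0$ because $\ell\not\equiv\pm\ell'\bmod u$.

\smallskip
\emph{Step 4: summing over $u,v,v'$.} Restrict to dyadic ranges $u\in(U,2U]$, $v\in(V/2,V]$ and $v'\in(V'/2,V']$. If these ranges contain any term, then Condition \ref{cond}(iii) for $q'$ implies \eqref{eq:separated}. Now fix
\[
\nu,\quad\kappa,\ \kappa',\quad i,\ i',\quad r,\ r',\quad x\bmod r,\quad x'\bmod r',\quad(\beta,\beta').
\]
Since $r\ll Q/U$ and $r'\ll Q/VV'$, there are $O(P_{0.4}^2B^6Q^2/UVV')$ choices.

With these data fixed, $c_q(x)$ depends only on $u$, and $c_{q'}(x')$ depends only on $(v,v')$. Each remaining summation condition also involves only $u$ or only $(v,v')$. For $u$ the conditions are that $ur\in\cQ$, $v_1(ur)=u$ and $u\nmid r'$, and those for $(v,v')$ are similar.

The weight in \eqref{eq:poisson} is $(1-y)_+$ with $y=M|\nu|/uvv'rr'\geqslant1/4P_{0.4}$. We separate its variables using
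\[
(1-y)_+=\frac1{2\pi i}\int_{(1)}y^{-s}\frac{ds}{s(s+1)},
\]
at the cost of a factor $O(P_{0.4})$. Lemma \ref{lem:trilinear} now bounds the sum over $u,v,v'$ by $O(B^4P_{0.4}UVV'/P_{0.6})$. Adding over the fixed data and the dyadic ranges, these terms contribute
\[
\ll MQ^2\,\frac{B^{10}P_{0.4}^3(\log Q)^3}{P_{0.6}}
\]
to \eqref{eq:poisson}. This and the three earlier error terms are $O(MQ^2/P_{0.5})$.
\end{proof}

\begin{corollary}[Bilinear forms]\label{cor:bilinear}
If $P_{0.1}\leqslant Z\leqslant P_{0.3}$, then for any complex numbers $\alpha_\ell,\beta_m$,
\[
\sum_{Z<\ell\leqslant2Z}\ \sum_{m\leqslant X/Z}\alpha_\ell\beta_mK(\ell m)\ll Q^2P_{0.1}^{-1/4}\|\alpha\|\|\beta\|.
\]
\end{corollary}

\begin{proof}
Put $M=2X/Z$. By Cauchy--Schwarz, the square of the absolute value of the left side is
\[
\ll\|\beta\|^2\sum_{\ell,\ell'}\alpha_\ell\overline{\alpha_{\ell'}}\sum_{m\in\Z}\Phi(m/M)K(\ell m)\overline{K(\ell'm)}.
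\]
For $\ell\neq\ell'$ we use Proposition \ref{prop:dispersion}. For $\ell=\ell'$ we use $K(0)=0$, the bound $\Phi(x)\ll\min(1,x^{-2})$, and Lemma \ref{lem:meansquare} with $\pm\ell$ and $T=2^kM$ for each $k\geqslant0$. This gives
\[
\ll\|\alpha\|^2\|\beta\|^2\,Q^2\Big(B^4\Big(M+\frac{Q^2}w\Big)\log Q+\frac{ZM}{P_{0.5}}\Big).
\]
Since $ZM\ll Q^2\log Q$ and $Z\geqslant P_{0.1}$, this is $\ll\|\alpha\|^2\|\beta\|^2Q^4P_{0.1}^{-1/2}$.
\end{proof}

\section{Averaging the central value over Galois orbits}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:orbits}}

We treat the three terms of \eqref{eq:afe} in turn. For each one, we take $z$ large enough that the error in Lemma \ref{lem:cosets} is negligible.

\begin{lemma}[Short contribution]\label{lem:short}
$\|A_{\rm short}\|_{\Gal}\ll\cL^{-4}$.
\end{lemma}

\begin{proof}
By \eqref{eq:RS}, the coefficients of $A_{\rm short}$ have $\ell^2$ norm $O(\sqrt{\log Q})$. So $\|A_{\rm short}\|_2\ll\sqrt{\log Q}$ by \eqref{eq:LS}. Let $H$ be the $z_2$-system with $S(q)=\{v_1(q)\}$. The error in Lemma \ref{lem:cosets} is $O(\cL(\log Q)^{-1/2})$. By \eqref{eq:duality}, and Lemma \ref{lem:meansquare} with $\ell=1$ and $T=X_1$,
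\[
\|A_{\rm short}\|_H\ll B^2\Big(\frac{X_1}{Q^2}+\frac1w\Big)^{1/2}\log Q\ll\exp(-\cL^4/3).\qedhere
\]
\end{proof}

\begin{lemma}[Long contribution]\label{lem:long}
$\|A_{\rm long}\|_{\Gal}\ll\cL^{-4}$.
\end{lemma}

\begin{proof}
The sum is supported on $X_1/2<n<X$, which is covered by $O(\cL^4)$ dyadic intervals. Write $A_{\rm long}=A'+A''$, where $A'$ contains the factorable $n$ and $A''$ the rest. By \eqref{eq:LS}, \eqref{eq:RS} and Lemma \ref{lem:factorable},
\[
\|A'\|_2\ll e^{Y_0}\cL^2,\qquad\|A''\|_2\ll e^{Y_0}\cL^2(\log Q)^{-1/20}.
\]
Thus $A''$ is negligible. For $A'$, let $H$ be the $z_1$-system using all $p\parallel q$. The error in Lemma \ref{lem:cosets} is $O(\cL^3e^{-Y_0})$.

A factorable $n$ is uniquely $\ell m$, where $\ell\in(P_{0.1},P_{0.3}]$ is $P_{0.2}$-smooth and $m$ is $P_{0.2}$-rough. Then $\lambda(n)=\lambda(\ell)\lambda(m)$. Split $\ell$ into $O(\log Q)$ ranges $(Z,2Z]$. In each range we may impose $m\leqslant X/Z$. We then separate $\ell$ from $m$ using
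\[
\Psi\Big(\frac nX\Big)-\Psi\Big(\frac n{X_1}\Big)=\frac1{2\pi i}\int_{(1/\log Q)}\tilde\Psi(s)(X^s-X_1^s)\,n^{-s}\,ds,
\]
which costs a factor $O(\cL)$. By \eqref{eq:duality}, \eqref{eq:RS} and Corollary \ref{cor:bilinear}, we get $\|A'\|_H\ll\cL(\log Q)^{3/2}P_{0.1}^{-1/4}$.
\end{proof}

\begin{lemma}[Dual contribution]\label{lem:dual}
$\|A_{\rm dual}\|_{\Gal}\ll\cL^{-4}$.
\end{lemma}

\begin{proof}
Consider first the terms $n>Q^2e^{-Y_0}$. We use \eqref{eq:dualweight} with $c=2$, and note that $Nq^4/X\ll Q^2e^{-2Y_0}$. By \eqref{eq:LS} and \eqref{eq:RS}, the terms $T<n\leqslant2T$ have $\|\cdot\|_2$ norm $\ll(Q^2e^{-2Y_0}/T)^2(1+T/Q^2)^{1/2}$. Summing dyadically gives $O(e^{-2Y_0})$.

The remaining $n$ are covered by the intervals $(Q^2e^{-2Y},Q^2e^{-Y}]$ with $Y=Y_j\leqslant2\log Q$. Fix one of them, and use \eqref{eq:dualweight} with $c=1/\log Q$. This writes its contribution as an integral, of total mass $O(\cL)$, of functions
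\[
F(\chi)=\omega\big(q,\chi(-1)\big)\,\chi(N)g(\chi)^4\sum_{n\leqslant Q^2e^{-Y}}a_n\bar\chi(n),\qquad|\omega|\leqslant1,\quad\|a\|\ll\sqrt Y.
\]
By \eqref{eq:LS}, $\|F\|_2\ll\sqrt Y$. Let $z=Y^{20}$, and let $H$ be the $z$-system with $S(q)=\{p_j(q)\}$.

Write $q=pr$ with $p=p_j(q)$, and $\chi=\eta\psi$ with $\eta\bmod p$ and $\psi\bmod r$. Then $g(\chi)=\eta(r)\psi(p)g(\eta)g(\psi)$. The sign $\chi(-1)$ is constant on cosets of $H(q)$. With $h=h_z(p)$, the indicator function of a coset $C=\eta_CH_z(p)$ is $\eta\mapsto h^{-1}\sum_{x^h\equiv1}\eta(x)\bar\eta_C(x)$. Therefore
\[
\sum_{\eta\in C,\ \eta\neq1}g(\eta)^4\eta(Nr^4)\bar\eta(n)=\frac{p-1}{h\sqrt p}\sum_{x^h\equiv1}\bar\eta_C(x)\,\cK_p\big(\overline{xNr^4}\,n\big).
\]
Summing over the $h$ cosets gives
\[
Q^2\|F\|_H\leqslant\sum_p\sqrt p\sum_{x^h\equiv1}\ \sum_{\substack{r\leqslant2Q/p\\p\nmid r}}\ \starsum_{\psi\bmod r}\Big|\sum_na_n\bar\psi(n)\cK_p\big(\overline{xNr^4}\,n\big)\Big|.
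\]
Here $p\nmid N$, $\exp(Y^\eps)<p\leqslant e^{Y/2}$ and $h\leqslant p^{1/8}$. In particular the sum over $n$ has length at most $Q^2/p^2$. By Cauchy--Schwarz and Lemma \ref{lem:kllarge}, the sum over $r$ and $\psi$ is $\ll p^{1/4}(Q/p)^2\sqrt Y$. Hence
\[
\|F\|_H\ll\sqrt Y\sum_{p>\exp(Y^\eps)}p^{-9/8}\ll\sqrt Y\exp(-Y^\eps/8).
\]
Lemma \ref{lem:cosets} now gives $\|F\|_{\Gal}\ll\cL Y^{-9}$. The total over all intervals is $\ll\cL^2\sum_jY_j^{-9}\ll\cL^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
Combine \eqref{eq:afe} with Lemmas \ref{lem:good}, \ref{lem:short}, \ref{lem:long} and \ref{lem:dual}, and replace $\eps$ by $\eps/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moduli}]
By Theorem \ref{thm:orbits}, we have $|\sum_\chi^*(L(\frac12,\pi\otimes\chi)-1)|\leqslant Q\cL^{-3}$ for all but $O(Q/\cL)$ of the $q\in\cQ$. Since $\phi^*(q)\gg Q\cL^{-2}$ for $q\not\equiv2\bmod4$, the first claim follows.

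The proofs of Lemmas \ref{lem:short}--\ref{lem:dual} also show that each term of \eqref{eq:afe} has $\|\cdot\|_2\ll\cL\sqrt{\log Q}$. By Theorem \ref{thm:orbits}, the sum of $L(\frac12,\pi\otimes\chi)$ over all primitive $\chi$ with conductor in $\cQ$ has modulus $\gg Q^2$. The second claim follows by Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonvanishing}}

The algebraic input is the following special case of a theorem of Grobner and Raghuram. Note that $s=\frac12$ is a critical point for every unitary cohomological $\pi$ on $\GL_4$.

\begin{theorem}[{Grobner--Raghuram \cite[Theorem 7.1.2]{GR}}]\label{thm:GR}
Let $\pi$ be as in Theorem \ref{thm:nonvanishing}. There are nonzero periods $\Omega^\pm({}^\sigma\pi)$ such that, for every $\sigma\in\mathrm{Aut}(\mathbb C)$ and every primitive $\chi$ with $\chi(-1)=\pm1$,
\[
\sigma\left(\frac{L(\frac12,\pi\otimes\chi)}{\Omega^\pm(\pi)\,\mathcal G(\chi)^2}\right)=\frac{L(\frac12,{}^\sigma\pi\otimes\chi^\sigma)}{\Omega^\pm({}^\sigma\pi)\,\mathcal G(\chi^\sigma)^2}.
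\]
Here $\mathcal G(\chi)\ne0$ is the Gauss sum of the Hecke character attached to $\chi$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
By Clozel \cite{Clo}, there is a number field $E$ such that ${}^\sigma\pi\cong\pi$ whenever $\sigma$ fixes $E$. So Theorem \ref{thm:GR} implies \eqref{eq:galois}. An orbit $\cO$ containing one vanishing twist then consists of vanishing twists, and it contributes $\#\cO$ to the sum in Theorem \ref{thm:orbits}. Hence there are $O(Q^2\cL^{-4})$ vanishing twists with conductor in $\cQ$. The other conductors in $(Q,2Q]$ coprime to $N$ carry $O(Q^2\cL^{-1+\eps})$ characters. Summing dyadically proves the quantitative statement.

An arbitrary primitive character is $\psi\chi$, where the conductor $d$ of $\psi$ divides a power of $N$ and the conductor of $\chi$ is coprime to $N$. For fixed $\psi$, the representation $\pi\otimes\psi$ satisfies \eqref{eq:galois} over $E(\psi)$, and it is unramified at the primes not dividing $N$. By the argument above it has $o(Q^2)$ vanishing twists by such $\chi$ of conductor at most $Q$. The number of characters of conductor at most $Q$ with $d>d_0$ is at most $Q^2\sum_{d\mid N^\infty,\,d>d_0}1/d$. This last sum tends to $0$ as $d_0\to\infty$. Since there are $\asymp Q^2$ primitive characters of conductor at most $Q$, the vanishing twists have density zero.
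\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:siegel}]
The spinor $L$-function of such a form is $L(s,\pi)$ for a self-dual cuspidal $\pi$ on $\GL_4$ of symplectic type. This is due to Pitale--Saha--Schmidt \cite{PSS} in full level. For paramodular forms it follows from Arthur's classification \cite{Art}; see \cite{Sch}. If the form has weight $\kappa\geqslant3$, then $\pi_\infty$ has infinitesimal character $(\pm\frac12,\pm(\kappa-\frac32))$. This is regular and algebraic, so $\pi$ is cohomological. Now apply Theorem \ref{thm:nonvanishing}, and use that a finite union of sets of density zero has density zero.
\end{proof}

\appendix

\section{Auxiliary proofs}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:good}]
We count the $q\leqslant2Q$ which fail each condition.

(i) The largest squarefull divisor exceeds $B$ for $O(Q/\sqrt B)$ values of $q$. With $\varpi$ running over primes, \eqref{eq:BT} gives
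\[
\sum_{q\leqslant2Q}\sum_{p\mid q}\log h_{z_2}(p)\leqslant2Q\sum_{\varpi\leqslant z_2}\sum_{k\geqslant1}\log\varpi\sum_{\substack{p\leqslant2Q\\p\equiv1\bmod\varpi^k}}\frac1p\ll Q\cL\log z_2\ll Q\cL^2.
\]
So the product in (i) exceeds $B$ for $O(Q/\cL)$ values of $q$.

(ii) We have $h_{z_1}(v)=2$ exactly when $v\equiv3\bmod4$ and $v\not\equiv1$ modulo each odd prime up to $z_1$. By the fundamental lemma of the sieve and the Bombieri--Vinogradov theorem, for $x\geqslant w$ there are $\gg x/(\log x\log z_1)$ such primes in $(x,2x]$. The sum of their reciprocals over each of the four ranges is therefore $\gg\cL/\log z_1\gg\cL^\eps$. By the upper bound sieve, $O(Q\exp(-c\cL^\eps))$ integers $q$ lack such a factor in one of the ranges, for some $c>0$. If (i) holds, each such factor divides $q$ exactly once.

(iii) Fix $v$, $k$ and $k'$. A prime $v'>w$ violating the inequality has $\log v'$ in an interval of length at most $2(\log Q)^{0.8}$. By Mertens' theorem, the reciprocals of these $v'$ sum to $O((\log Q)^{-0.15})$. So $O(Q\cL(\log Q)^{0.12-0.15})$ values of $q$ fail.

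(iv) Let $Y=Y_j$ and $z=Y^{20}$, and note that $\cL\leqslant Y^2$ and $e^{Y/2}\leqslant Q$. By the upper bound sieve, $O(QY^{\eps-1})$ integers $q$ have no prime factor in the stated range. Only $O(Q\exp(-Y^\eps))$ are divisible by the square of such a prime. By \eqref{eq:BT} and Rankin's trick with exponent $1/\log z$, the number having such a prime factor $p$ with $h_z(p)>p^{1/8}$ is
\[
\ll Q\cL\sum_{\substack{d>\exp(Y^\eps/8)\\d\text{ is $z$-smooth}}}\frac1{\phi(d)}\ll Q\cL\exp\Big(-\frac{Y^\eps}{8\log z}\Big)\log z\ll\frac QY.
\]
Summing over $j$ gives $O(QY_0^{\eps-1})$, which is $O(Q\cL^{-1+2\eps})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:factorable}]
We may replace $|\lambda(n)|^2$ by the multiplicative function $f(n)$. Put $P=P_{0.2}$, and let $\ell(n)$ be the largest $P$-smooth divisor of $n$. In this proof $m$ always denotes a $P$-rough integer.

Let $\sqrt Q\leqslant y\leqslant Q^3$. By \eqref{eq:RS},
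\[
\log P\sum_{m\leqslant y}\frac{f(m)}m\ll\sum_{\ell\leqslant P}\frac{f(\ell)}\ell\sum_{m\leqslant y}\frac{f(m)}m\leqslant\sum_{n\leqslant yP}\frac{f(n)}n\ll\log Q.
\]
The identity $f\log=f*\Lambda_f$ then gives
\[
\sum_{m\leqslant y}f(m)\log m\leqslant\sum_{m\leqslant y}f(m)\sum_{d\leqslant y/m}\Lambda_f(d)\ll\frac{y\log Q}{\log P}.
\]
Treating $m\leqslant\sqrt y$ by \eqref{eq:RS}, we obtain $\sum_{m\leqslant y}f(m)\ll y/\log P$. So the $n\leqslant x$ with $\ell(n)\leqslant P_{0.1}$ contribute
\[
\ll\frac x{\log P}\sum_{\ell\leqslant P_{0.1}}\frac{f(\ell)}\ell\ll x(\log Q)^{-1/10}.
\]

Next, applying $f\log=f*\Lambda_f$ to $\ell(n)$ gives
\[
\sum_{n\leqslant x}f(n)\log\ell(n)=\sum_{p\leqslant P}\sum_{k\geqslant1}\Lambda_f(p^k)\sum_{n\leqslant x/p^k}f(n)\ll x\sum_{p\leqslant P}\sum_{k\geqslant1}\frac{\Lambda_f(p^k)}{p^k}\ll x\log P.
\]
In the last step we used the second estimate of \eqref{eq:RS} for $p^k\leqslant P^{17}$, and the third for $p^k>P^{17}$. Hence the $n\leqslant x$ with $\ell(n)>P_{0.3}$ contribute $\ll x\log P/\log P_{0.3}=x(\log Q)^{-1/10}$.
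\end{proof}

\section{Glossary}\label{sec:glossary}

\begin{center}
\begin{tabular}{ll}
$\cL$, $B$ & $\log\log Q$ and $\exp(\cL^3)$\\
$P_a$, $w$ & $\exp((\log Q)^a)$ and $P_{0.95}$\\
$Y_j$ & $2^j\cL^{1-\eps}$\\
$X$, $X_1$ & $Q^2e^{2Y_0}$ and $Q^2\exp(-\cL^4)$, the cutoffs in \eqref{eq:afe}\\
$z_1$, $z_2$ & $e^{4Y_0}$ and $(\log Q)^2$\\
$h_z(p)$ & Largest $z$-smooth divisor of $p-1$\\
$H_z(p)$ & Characters modulo $p$ of $z$-rough order\\
$\cQ$, $v_i(q)$, $p_j(q)$ & Conductors and prime factors from Conditions \ref{cond}\\
$\|\cdot\|_{\Gal}$, $\|\cdot\|_H$ & Seminorms summing over Galois orbits and over cosets\\
$K$ & $H$-kernel \eqref{eq:kernel}\\
$\cK_p$ & Hyper-Kloosterman sum with the trivial character removed\\
$\cX(q)$ & Residue classes appearing in Lemma \ref{lem:fourier}\\
$\Phi$, $\Psi$ & Fej\'er kernel and smooth cutoff
\end{tabular}
\end{center}

\end{document}
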